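# Jump-induced universal dynamics in polynomial vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vector field is called universal if its first return maps to small transverse balls, suitably magnified, approximate every orientation-preserving embedding of the ball in every $C^r$-norm. Universal systems are usually obtained from infinitely many independent perturbations. Here, we write down, for every $n\ge3$, a single polynomial vector field on $\mathbb R^n$ that is universal; in the plane, no such field exists. The orbits of our model alternate between slow drift and fast jumps. Their return map is piecewise affine to leading order, and the correction terms can be prescribed by choosing where the orbit starts. The coefficients lie in $\mathbb Z[\pi]$, and universality survives the addition of any vector field that is divisible by a certain fixed polynomial. In particular, one polynomial equation in $\mathbb R^3$ contains infinitely many copies of the suspension of every hyperbolic attractor of an orientation-preserving disc embedding.

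## 1 Introduction

A basic question in the qualitative theory of differential equations is how far the form of an equation restricts its phase portrait. For polynomial vector fields in the plane, the restriction is severe: by the theorem of Écalle [7] and Ilyashenko [12], they have only finitely many limit cycles. In three dimensions, infinitely many attracting cycles can coexist; see [17] and the references therein. Still, a polynomial vector field is specified by finitely many numbers, and one might expect some robust phenomena to be out of its reach, or to occur only finitely often. Novaes and Pereira [16], for instance, ask whether the degree bounds the number of isolated invariant tori.

The opposite of such restrictions is *universal dynamics*, a notion due to Bonatti and Díaz [4] and to Turaev [20, 21]. A system is universal if its magnified return maps are dense among all dynamical systems of the appropriate dimension. Universal maps are generic in certain Newhouse domains [9, 15, 21], and they exist arbitrarily close to the identity [3, 21]. Conservative versions have been found among steady Euler flows [2], and in a family of models from celestial mechanics with an unbounded number of bodies [8].

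These constructions draw on an unlimited supply of parameters, since each new target is reached by a new perturbation. Polynomial approximation does not remove that need, as the degree then grows with the target and with the accuracy. The question thus remains whether a *polynomial* vector field can be universal. We have not found it answered in the literature, even if the coefficients are allowed to vary with the target at fixed degree.

In this paper, we settle that question in every dimension: *universal polynomial vector fields on $\mathbb R^n$, $n\ge2$, exist if and only if $n\ge3$* (Theorem 3.4). Our examples are explicit, and the same field serves for all targets and all orders of differentiability.

Our use of jumps is loosely inspired by the work of Patsios, Huzak, Popović, and De Maesschalck [18] on jump-induced mixed-mode oscillations. They concatenate slow segments and fast jumps into a loop, magnify a small window around it, and associate a piecewise affine map (PAM) to the limiting return map. They then prove an inverse theorem, by which a prescribed PAM is realised through the choice of coefficients. Our construction resembles that scheme in outline, with two notable differences. First, our jumps occur at prescribed sheets rather than at folds, so that no direction is collapsed. Second, the singular perturbation parameter and the data of the inverse problem are functions of the state. The inverse problem is hence solved by choosing the window, with the equation kept fixed.

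Three further ideas are borrowed. Cutting a diffeomorphism into factors that act on different small balls goes back to Ruelle and Takens [19]. Storing arbitrary data in a few real numbers by Diophantine approximation underlies the universal formulae and equations of [5, 6, 22], which approximate functions rather than return maps. The Lie algebra argument in Section 5.3 is of a type used in [1, 3].

We define the model in Section 2 and state our results in Section 3. The effect of the jumps is computed in Section 4, and the proofs are completed in Section 5. Section 6 contains examples, and Section 7 some open questions.

## 2 Slow-fast model and assumptions

We fix $n\ge3$ and set $d=n-2$. Points of $\mathbb R^n$ are written as $(x_1,x_2,x_3,y)$, where $y\in\mathbb R^{n-3}$ is absent for $n=3$. Let
$$a=x_1^2+x_2^2-1,\qquad w=a+\mathrm i x_3 .$$
All orbits of interest lie near the circle $\mathcal C=\{w=0,\ y=0\}$. On $\{0<|w|<1\}$, we use $y$ and
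$$\psi=2\arg(x_1+\mathrm ix_2),\qquad \theta=2\arg w,\qquad I=|w|^{-2}$$
as coordinates, with $\psi,\theta\in\mathbb R/4\pi\mathbb Z$. We abbreviate $q=(q_1,\dots,q_d)=(\theta,y)$.

Because the angles are doubled, their sines and cosines are rational functions on $\mathbb R^n$. The coordinate vector fields are rational as well:
$$\partial_\psi=\tfrac12(x_1\partial_{x_2}-x_2\partial_{x_1}),\quad \partial_\theta=\tfrac12(a\partial_{x_3}-x_3\partial_a),\quad \partial_I=-\tfrac12|w|^2(a\partial_a+x_3\partial_{x_3}),$$
where $\partial_a=(x_1\partial_{x_1}+x_2\partial_{x_2})/(2x_1^2+2x_2^2)$.

For $j=1,\dots,2d+2$, we define
$$h_j=\frac{I^4}4+I^2\Big(\sin\theta+\sum_{l=2}^dq_l\cos l\theta\Big)+\frac I{j+1+\cos\theta}. \tag{2.1}$$
We choose $I_0>1$ so large that $h_j>1$ and $\partial_Ih_j>0$ on $\mathcal U=\{I>I_0,\ |y|<1\}$. There, $(q,h_j)$ may replace $(q,I)$ as coordinates, with coordinate vector fields
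$$D_{j,l}=\partial_{q_l}-\frac{\partial_{q_l}h_j}{\partial_Ih_j}\,\partial_I\quad(l=1,\dots,d),\qquad N_j=\frac1{\partial_Ih_j}\,\partial_I .$$
Writing $l(j)=\lceil j/2\rceil$, we introduce the *kicks*
$$K_j=\begin{cases}I^{-2}\cos\theta\;D_{j,l(j)}&\text{if }l(j)\le d,\\ \cos\theta\;(D_{j,1}+N_j)&\text{if }l(j)=d+1.\end{cases}$$
The model has $M=6d+7$ jumps, with directions $V_i$ and widths $\epsilon_i$ as follows.

| $i$ | $V_i$ | $\epsilon_i$ |
|---|---|---|
| $3j-2$ | $h_jD_{j,1}$ | $h_j^{-3}$ |
| $3j-1$ | $K_j$ | $I^{-12}$ |
| $3j$ | $-h_jD_{j,1}$ | $h_j^{-3}$ |
| $M$ | $I\partial_\theta$ | $I^{-12}$ |

**Assumption 1 (Jump sheets).** The angles $0<\psi_1<\dots<\psi_M<2\pi$ have rational sines and cosines. For example, one may take $\psi_i=2\arctan i$.

The jumps are localised by the Poisson kernel
$$\kappa(\psi,\epsilon)=\frac{\epsilon}{2\pi\big(\sin^2\frac\psi2+\epsilon^2\cos^2\frac\psi2\big)},\qquad\int_0^{2\pi}\kappa(\psi,\epsilon)\,d\psi=1\quad(\epsilon>0).$$
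Our model is
$$Y=\partial_\psi+\sum_{i=1}^M\kappa(\psi-\psi_i,\epsilon_i)\,V_i. \tag{2.2}$$
It is a rational vector field on $\mathbb R^n$, and every division in its definition is by a function without zeros in $\mathcal U$. Squaring a product of denominators, we obtain a polynomial $Q$ with integer coefficients that is positive on $\mathcal U$ and for which
$$X=\pi QY$$
is a polynomial vector field with coefficients in $\mathbb Z[\pi]$. In $\mathcal U$, the fields $X$ and $Y$ have the same oriented orbits.

**Assumption 2 (Higher-order terms).** We consider $X_P=\pi Q\,(Y+|w|^{48}P)$, where $P$ is an arbitrary, but fixed, $C^\infty$ vector field on $\mathbb R^n$. Constants below may depend on $P$.

The widths $\epsilon_i$ tend to zero as $I\to\infty$, so that (2.2) is singularly perturbed near $\mathcal C$. Away from the sheets $\psi\equiv\psi_i \pmod{2\pi}$, the angle $\psi$ advances while $(q,I)$ is almost frozen. At the $i$-th sheet, the orbit jumps along $V_i$ for approximately unit time. For $I$ large, we use $\psi$ as the independent variable, and we lift $\psi$ and $\theta$ to $\mathbb R$. A *step* is the passage from $\psi_0\in2\pi\mathbb Z$ to $\psi_0+2\pi$. One revolution in $\mathbb R^n$ consists of two steps.

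## 3 Statement of results

Let $\Pi$ denote the transition map of $X_P$ over one step. Jumps $3j-2$ and $3j$ are opposite twists, and the three jumps with index $j$ almost cancel. To leading order, only the last jump remains, which sends $\theta$ to $\theta+I$. If $I\equiv c \pmod{2\pi}$ with $0<c<2\pi$, and if $\theta$ is represented by $Z\in[c-2\pi,c)$, we obtain the PAM
$$Z\mapsto\begin{cases}Z+c&\text{for }Z<0,\\ Z+c-2\pi&\text{for }Z\ge0.\end{cases} \tag{3.1}$$
It has the form considered in [18], with both slopes equal to one. When $c/2\pi$ is rational, all its orbits are periodic, and the dynamics is decided by the correction terms.

To see these terms, we magnify. For $\vartheta\in\mathbb R$ and $J$ large, the *window* $\sigma_{\vartheta,J}$ assigns to $z=(\xi,\eta)\in\mathbb R^d\times\mathbb R$ the point
$$q=(\vartheta,0)+J^{-2}\xi,\qquad I=J+J^{-3}\eta .$$
Let $e_1,\dots,e_{d+1}$ be the standard basis of $\mathbb R^{d+1}$, and set
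$$k(\vartheta)=(\cos\vartheta,\dots,\cos d\vartheta,1),\qquad v_l(\vartheta)=e_l-\cos (l\vartheta)\,e_{d+1}\ \ (l\le d),\qquad v_{d+1}=e_{d+1}.$$
The $v_l$ form a basis, with $k\cdot v_l=0$ for $l\le d$ and $k\cdot v_{d+1}=1$.

**Definition 3.1.** Let $E_l(\vartheta,\varphi)$ be the time-one map of the vector field $\cos(k(\vartheta)\cdot z+\varphi)\,v_l(\vartheta)$. The *associated map* with angle $\vartheta$ and phases $\boldsymbol\varphi\in\mathbb R^{2d+2}$ is
$$S(\vartheta,\boldsymbol\varphi)=E_{l(2d+2)}(\vartheta,\varphi_{2d+2})\circ\dots\circ E_{l(1)}(\vartheta,\varphi_1).$$

The map $S$ depends smoothly and $2\pi$-periodically on $\vartheta$ and on each phase. Each $E_l$ occurs twice in succession, and
$$E_l(\vartheta,\varphi+\pi)=E_l(\vartheta,\varphi)^{-1}. \tag{3.2}$$
Hence, the *idle* phases $(0,\pi,\dots,0,\pi)$ give the identity, whatever the angle.

**Theorem 3.1.** *Let $B\subset\mathbb R^{n-1}$ be a closed ball, and let $r\ge1$. There is $C>0$ such that, for all large $J$ and all $\vartheta$, the orbits starting in $\sigma_{\vartheta,J}(B)$ complete one step within $\{|I-J|\le1,\ |y|\le CJ^{-2}\}$. Moreover,*
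$$\big\|\sigma_{\vartheta+J,J}^{-1}\circ\Pi\circ\sigma_{\vartheta,J}-S\big(\vartheta,\boldsymbol\varphi(\vartheta,J)\big)\big\|_{C^r(B)}\le C/J,$$
*where*
$$\varphi_j(\vartheta,J)=\vartheta+\frac{J^4}4+J^2\sin\vartheta+\frac J{j+1+\cos\vartheta}. \tag{3.3}$$

Next, we show that all phases along a periodic orbit of (3.1) can be prescribed simultaneously. The square of $F$ below arises because an orbit of odd period has to be traversed twice before it closes in $\mathbb R^n$.

**Theorem 3.2.** *Let $F$ be a finite composition of associated maps. Let $B\subset B'$ be closed balls with $F^2(B)\subset\operatorname{int}B'$, and let $r\ge1$ and $\beta>0$. Then there are $\theta_0$ and arbitrarily large $J$ with the following property. The first return map of $X_P$ to the section $\sigma_{\theta_0,J}(B')\subset\{\psi=0\}$ is defined and smooth on $\sigma_{\theta_0,J}(B)$, and in window coordinates it is $\beta$-close to $F^2$ in $C^r(B)$.*

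The third result is our inverse theorem. We denote the closed unit ball in $\mathbb R^{n-1}$ by $\mathbb B$.

**Theorem 3.3.** *Let $g:\mathbb B\to\mathbb R^{n-1}$ be an orientation-preserving $C^\infty$ embedding. There is $\lambda>0$ such that $g$ is a $C^\infty$-limit of maps $z\mapsto\lambda^{-1}F^2(\lambda z)$, where each $F$ is a finite composition of associated maps.*

**Definition 3.2.** A vector field on $\mathbb R^n$ is *universal* if the following holds for every $g$ as in Theorem 3.3, every $r\ge1$, and every $\beta>0$. There are a closed ball $B$ containing $\mathbb B\cup g(\mathbb B)$ in its interior, and an embedding $\sigma:B\to\mathbb R^n$ transverse to the field, such that the first return map $\Pi_\sigma$ to $\sigma(B)$ is defined and smooth on $\sigma(\mathbb B)$, with
$$\|\sigma^{-1}\circ\Pi_\sigma\circ\sigma-g\|_{C^r(\mathbb B)}<\beta .$$

This is the version for flows of the definition in [21]. We can now state our main result.

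**Theorem 3.4.** *For every $n\ge3$, the polynomial vector field $X$ is universal, and so is $X_P$ for every $P$. The sections, and the orbits up to their return, can be taken in any given neighbourhood of $\mathcal C$. No polynomial vector field on $\mathbb R^2$ is universal.*

**Remark 1.** No coefficient has to be chosen generically. Taking $P$ polynomial, we see that the polynomial vector fields of degree at most $D$, which form a space of dimension of order $D^n$, contain for large $D$ an affine subspace of codimension $O(D^{n-1})$ that consists entirely of universal fields.

## 4 Computation of associated map

We work in the strip $\{|I-J|\le1,\ |y|\le\frac12\}$, with $J$ large. In this section and in Section 5.1, $f=O(J^s)$ means that, for every $r$, the function $f$ *and its partial derivatives up to order $r$* are bounded by $C_rJ^s$. Here, $C_r$ is independent of $J$, $\psi$, and $\vartheta$. Derivatives are taken in the coordinates in use, but never with respect to $\psi$.

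Each of the following functions is a power of $I$ times a function that is smooth in $(q,1/I)$ up to $1/I=0$. Therefore,
$$h_j=O(J^4),\quad \partial_{q_l}h_j=O(J^2),\quad(\partial_Ih_j)^{\pm1}=O(J^{\pm3}),\quad\epsilon_i^{\pm1}=O(J^{\mp12}). \tag{4.1}$$
It follows that $D_{j,l}=\partial_{q_l}+O(J^{-1})\partial_I$ and $N_j=O(J^{-3})\partial_I$. Thus, an estimate in the coordinates $(q,I)$ remains valid in $(q,h_j)$. It also follows that every $V_i$ has $q$-components $O(J^4)$ and $I$-component $O(J^3)$.

For the kernel, let $\tau=\epsilon^2\cos^2\frac\psi2\big/\big(\sin^2\frac\psi2+\epsilon^2\cos^2\frac\psi2\big)\in[0,1]$. Then $\epsilon\partial_\epsilon\log\kappa=1-2\tau$ and $\epsilon\partial_\epsilon\tau=2\tau(1-\tau)$. By induction,
$$|(\epsilon\partial_\epsilon)^s\log\kappa|\le C_s\quad\text{and}\quad|(\epsilon\partial_\epsilon)^s\kappa|\le C_s\kappa\qquad(s\ge1). \tag{4.2}$$
Consequently, $\kappa(\psi-\psi_i,\epsilon_i)$ is $O(J^{12})$ everywhere, and it is $O(J^{-12})$ at a fixed distance from the $i$-th sheet.

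We take $\psi_0=0$, the other steps being identical, and we divide $[0,2\pi]$ into consecutive intervals $\Delta_1,\dots,\Delta_M$ with $\psi_i\in\operatorname{int}\Delta_i$. On $\Delta_i$, the orbits of $X_P$ satisfy
$$\frac{d(q,I)}{d\psi}=\kappa(\psi-\psi_i,\epsilon_i)V_i+\mathcal R, \tag{4.3}$$
where $\mathcal R$ has $q$-components $O(J^{-8})$ and $I$-component $O(J^{-9})$.

For the contribution of the other jumps to $\mathcal R$, these bounds follow from the above. As for $P$, its $\psi$-component is $O(1)$ and its remaining components are $O(J^{3/2})$, and all are multiplied by $I^{-24}$. Division by the total $\psi$-component $1+O(J^{-24})$ changes the $q$-components by $O(J^{-24+12+4})$ and the $I$-component by $O(J^{-24+12+3})$, as required.

We set $h_0=I$. By (4.1), all components of $\mathcal R$ are $O(J^{-6})$ in each of the coordinate systems $(q,h_j)$, $j=0,\dots,2d+2$.

Finally, let $G$ be the time-one map of $\dot u=\cos u$, so that $G(u+2\pi)=G(u)+2\pi$.

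**Proposition 4.1.** *Let $h=h_j$. Consider initial data with $|y|\le\frac14$ and $|h-J^4/4|\le J^3/4$; for $j=0$, replace the latter condition by $|I-J|\le\frac12$. Then the solution of (4.3) stays in the strip on $\Delta_i$, and $y$ varies by $O(J^{-2})$. In the coordinates $(q,h)$, the passage across $\Delta_i$ acts as follows.*

1. *If $V_i=\pm hD_{j,1}$, or if $i=M$ with $j=0$ and the plus sign, then $(\theta,y,h)\mapsto(\theta\pm h,y,h)+O(J^{-6})$.*
2. *If $V_i=K_j$ and $l=l(j)\le d$, then $q_l\mapsto q_l+J^{-2}\cos\theta+O(J^{-3})$, and the other coordinates change by $O(J^{-6})$.*
3. *If $V_i=K_j$ and $l(j)=d+1$, then $\theta\mapsto G(\theta)+O(J^{-1})$, while $y$ and $h-\theta$ change by $O(J^{-6})$.*

*Proof.* We use the following consequence of Gronwall's inequality and the variational equations. Suppose that, for every $r$, the $C^r$-norm of a right-hand side has bounded integral over $\Delta_i$. Then the solution operator has bounded derivatives, and a perturbation whose $C^r$-norms have integrals of order $J^{-s}$ changes it by $O(J^{-s})$.

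For $j\ge1$, the set $\{|y|\le\frac12,\ |h_j-J^4/4|\le J^3/2\}$ lies in the strip. The estimates below show that $h$ varies by $O(1)$, by $O(J^{-6})$ if $j=0$, and that $y$ varies by $O(J^{-2})$. Hence, the solution never leaves the strip.

(1) Here, $\epsilon_i$ is a fixed power of $h$. Let $\mu(\psi,h)$ be the integral of $\kappa(\cdot-\psi_i,\epsilon_i(h))$ from the left end of $\Delta_i$ to $\psi$. By (4.2), all $(h\partial_h)^s\mu$ are bounded, so that $\partial_h(h\mu)=O(1)$. The variable $\hat\theta=\theta\mp h\mu$ satisfies
$$\hat\theta'=\mathcal R_\theta\mp\partial_h(h\mu)\,\mathcal R_h .$$
Thus, in the coordinates $(\hat\theta,y,h)$, the whole right-hand side is $O(J^{-6})$, and the passage is the identity up to $O(J^{-6})$. At the right end of $\Delta_i$, we have $\mu=1+O(J^{-12})$, and hence $h\mu=h+O(J^{-8})$.

(2) Let $\kappa_*=\kappa(\psi-\psi_i,J^{-12})$, whose integral over $\Delta_i$ is $1+O(J^{-12})$. Since $\log(I/J)=O(J^{-1})$, the first bound in (4.2) gives $\kappa(\psi-\psi_i,I^{-12})=\kappa_*(1+O(J^{-1}))$. Therefore,
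$$q_l'=J^{-2}\kappa_*\big(\cos\theta+O(J^{-1})\big)+O(J^{-6}),$$
and the derivatives of the other coordinates are $O(J^{-6})$. The solution operator is thus the identity up to $O(J^{-2})$ throughout $\Delta_i$. Substituting this into the equation for $q_l$ and integrating gives the claim.

(3) In the same way, $\theta'=\kappa_*(\cos\theta+O(J^{-1}))+O(J^{-6})$. The field $K_j$ annihilates $y$ and $h-\theta$, so their derivatives are $O(J^{-6})$. Comparison with $\theta'=\kappa_*\cos\theta$ completes the proof. $\square$

We now compose jumps $3j-2$, $3j-1$, and $3j$. The first twist moves the point to the angle $\theta+h$, the kick acts there, and the second twist subtracts the new value of $h$ from the angle. For $l=l(j)\le d$, the result is
$$q\mapsto q+J^{-2}\cos(\theta+h)\,e_l+O(J^{-3}),\qquad h\mapsto h+O(J^{-6}). \tag{4.4}$$
For $l(j)=d+1$, the kick preserves the difference between the angle and $h$ up to $O(J^{-6})$. The second twist therefore restores $\theta$ to that accuracy, and
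$$q\mapsto q+O(J^{-6}),\qquad h\mapsto G(\theta+h)-\theta+O(J^{-1}). \tag{4.5}$$
In this way, a rational vector field produces a force with the rapidly varying phase $\theta+h_j$.

## 5 Proof of main results

### 5.1 Proof of Theorem 3.1

Let $\chi=h_j-h_j(\vartheta,0,J)$, where the last term is the value at the centre of the window. Taylor expansion of (2.1) gives, for $z$ in any fixed ball,
$$\chi=k(\vartheta)\cdot z+O(J^{-1}),\qquad\theta+h_j=\varphi_j(\vartheta,J)+\chi+O(J^{-2}).$$
Indeed, the first term in (2.1) contributes $\eta+O(J^{-4})$ to $\chi$. The second contributes $\sum_l\xi_l\cos l\vartheta+O(J^{-2})$, and the third $O(J^{-1})$. In particular, $h_j-J^4/4$ is of order $J^2$ on the window, and Proposition 4.1 applies.

Passing from $(q,h_j)$ to $(\xi,\chi)$ multiplies errors in $q$ by $J^2$ and does not enlarge derivatives. Hence, up to $O(J^{-1})$, the maps (4.4) and (4.5) become
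$$(\xi,\chi)\mapsto\big(\xi+\cos(\chi+\varphi_j)e_l,\ \chi\big)\qquad\text{and}\qquad(\xi,\chi)\mapsto\big(\xi,\ G(\chi+\varphi_j)-\varphi_j\big).$$
These are the expressions for $E_{l(j)}(\vartheta,\varphi_j)$ in the linear coordinates $(\xi,k\cdot z)$. Thus, the $j$-th triple of jumps acts in the window as $E_{l(j)}(\vartheta,\varphi_j)+O(J^{-1})$. Each $E_l$ moves points by at most $2$ and has uniformly bounded derivatives. We may therefore compose the $2d+2$ triples, obtaining $S(\vartheta,\boldsymbol\varphi(\vartheta,J))+O(J^{-1})$.

By Proposition 4.1(1), the last jump sends $(\theta,y,I)$ to $(\theta+I,y,I)+O(J^{-6})$. From the window $\sigma_{\vartheta,J}$ to the window $\sigma_{\vartheta+J,J}$, this map reads
$$(\xi,\eta)\mapsto(\xi+J^{-1}\eta\,e_1,\ \eta)+O(J^{-3}),$$
which is the identity up to $O(J^{-1})$. $\square$

### 5.2 Proof of Theorem 3.2

Write $F=S(\vartheta_\ell,\boldsymbol\varphi^\ell)\circ\dots\circ S(\vartheta_1,\boldsymbol\varphi^1)$. We decrease $\beta$, if necessary, so that the closed $\beta$-neighbourhood of $F^2(B)$ lies in $\operatorname{int}B'$.

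*Choice of the periodic orbit.* Fix an irrational $\alpha\in(0,1)$. Every tail of the sequence $2\pi\alpha\nu$ is dense modulo $2\pi$. We can hence find integers $0\le\nu_1<\dots<\nu_\ell$ with $2\pi\alpha\nu_s$ as close to $\vartheta_s$ modulo $2\pi$ as we wish. Next, we take a large odd prime $N>\nu_\ell$, the integer $p$ nearest to $\alpha N$, and a small $\theta_0$. Then $0<p<N$, and
$$\theta_\nu=\theta_0+2\pi p\nu/N$$
is an orbit of (3.1) of minimal period $N$, for $c=2\pi p/N$.

For $0\le\nu<N$, we define target phases $\boldsymbol\varphi^{(\nu)}$ as follows: they equal $\boldsymbol\varphi^s$ if $\nu=\nu_s$, and they are idle otherwise. Then
$$F_1:=S(\theta_{N-1},\boldsymbol\varphi^{(N-1)})\circ\dots\circ S(\theta_0,\boldsymbol\varphi^{(0)})=S(\theta_{\nu_\ell},\boldsymbol\varphi^\ell)\circ\dots\circ S(\theta_{\nu_1},\boldsymbol\varphi^1).$$
By continuity, the choices can be made so that $\|F_1^2-F^2\|_{C^r(B)}<\beta/2$ for all $\theta_0$ in an interval about $0$. We fix $p$ and $N$ accordingly.

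*Choice of the phases.* For $m=0,1,2,\dots$, let $J_m=2\pi(m+p/N)$, so that $\theta_0+\nu J_m\equiv\theta_\nu \pmod{2\pi}$. We claim that, for all but countably many $\theta_0$, the sequence
$$\big(\varphi_j(\theta_\nu,J_m)\big)_{1\le j\le2d+2,\ 0\le\nu<N},\qquad m=0,1,2,\dots, \tag{5.1}$$
is equidistributed in the torus $(\mathbb R/2\pi\mathbb Z)^{(2d+2)N}$.

We use two theorems of Weyl [14, Chapter 1]. A sequence in a torus is equidistributed if every non-trivial integer combination of its components is equidistributed on the circle. The values of a real polynomial at the non-negative integers are equidistributed modulo $1$ if some coefficient other than the constant term is irrational.

Let $(c_{j\nu})$ be a non-zero integer vector. By (3.3), the expression $\frac1{2\pi}\sum c_{j\nu}\varphi_j(\theta_\nu,J_m)$ is a polynomial in $m$, in which the coefficient of $m$ equals
$$\sum_{j,\nu}c_{j\nu}\Big(J_0^3+2J_0\sin\theta_\nu+\frac1{j+1+\cos\theta_\nu}\Big). \tag{5.2}$$
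This is a meromorphic function of $\theta_0\in\mathbb C$. If $c_{j\nu}\neq0$, the corresponding term has poles exactly at
$$\theta_0\equiv\pi-2\pi p\nu/N\pm\mathrm i\operatorname{arcosh}(j+1)\pmod{2\pi}.$$
As $p$ and $N$ are coprime, distinct pairs $(j,\nu)$ have no pole in common. Hence, (5.2) is not constant, and it is rational for only countably many real $\theta_0$. There are countably many vectors $(c_{j\nu})$, so the claim follows.

We fix such a $\theta_0$ in the interval chosen above. Along some sequence $m\to\infty$, the phases (5.1) then converge to the target phases modulo $2\pi$.

*The return map.* We apply Theorem 3.1 to $2N$ consecutive steps, with $J=J_m$. As $N$ is fixed and associated maps move points by a bounded amount, all window coordinates stay in a fixed ball. Along our sequence, the transition map from $\sigma_{\theta_0,J}$ to $\sigma_{\theta_0+2NJ,J}$ therefore converges to $F_1^2$ in $C^r(B)$.

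After $2N$ steps, $\psi$ has increased by $4\pi N$, and the centre of the window has moved by $2NJ=4\pi(mN+p)$. The initial and final windows thus coincide in $\mathbb R^n$. For large $m$, the transition map is $\beta$-close to $F^2$, and the orbit lands in $\sigma_{\theta_0,J}(B')$.

It remains to exclude an earlier return. The orbit meets $\{\psi\equiv0 \bmod 4\pi\}$ only after an even number $\nu$ of steps. If $\nu$ is even and $0<\nu<2N$, then $N$ does not divide $\nu$, since $N$ is odd. Hence $\theta_\nu\not\equiv\theta_0 \pmod{2\pi}$. At that moment, $\theta$ is within a constant times $J^{-2}$ of $\theta_\nu$ modulo $2\pi$, so the orbit misses the section for large $J$. $\square$

### 5.3 Proof of Theorem 3.3

The functions $1,\cos\vartheta,\dots,\cos d\vartheta$ are linearly independent. We can therefore choose angles $\vartheta_1,\dots,\vartheta_{d+1}$ for which the vectors $k_s=k(\vartheta_s)$ form a basis of $\mathbb R^{d+1}$. Let $L$ be the lattice they generate. We call a function *periodic* if it is invariant under translation by all $z$ with $k_s\cdot z\in2\pi\mathbb Z$ for every $s$. The diffeomorphisms $f$ for which $f-\mathrm{id}$ is periodic form a topological group $\mathcal D$ in the $C^\infty$ topology.

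Let $\Gamma\subset\mathcal D$ consist of all finite compositions of maps $S(\vartheta_s,\boldsymbol\varphi)$. Leaving all but one pair of phases idle, we see that $\Gamma$ is the semigroup generated by the products $E_l(\vartheta_s,\varphi')\circ E_l(\vartheta_s,\varphi)$. By (3.2), the inverse of such a product has the same form. Hence, $\Gamma$ and its closure $\overline\Gamma$ are groups. We set
$$\mathfrak g=\{V\text{ smooth and periodic}:\ \exp(tV)\in\overline\Gamma\text{ for all }t\in\mathbb R\}.$$

We recall a standard product formula. If $c(t)\in\mathcal D$ satisfies $c(t)=\mathrm{id}+tV+o(t)$ in every $C^r$-norm as $t\downarrow0$, then $c(t/m)^m\to\exp(tV)$ in $\mathcal D$ as $m\to\infty$, for each $t>0$. This is the convergence theorem for consistent one-step methods, applied to the prolongation of $V$ to $r$-jets. In particular, $V\in\mathfrak g$ whenever $c(t)\in\overline\Gamma$ for small $t>0$.

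Applied to $\exp(tV)\circ\exp(tW)$ and to the commutator of $\exp(\sqrt tV)$ and $\exp(\sqrt tW)$, the formula shows that $\mathfrak g$ is a Lie algebra. It is closed, since flows depend continuously on the vector field.

*Plane waves belong to $\mathfrak g$.* Fix $s$, write $u=k_s\cdot z+\varphi$, and consider the curve
$$c(t)=E_l(\vartheta_s,\varphi)^{-1}\circ E_l(\vartheta_s,\varphi+t)\in\Gamma .$$
For $l\le d$, we have $c(t)z=z+(\cos(u+t)-\cos u)v_l$, so that $\sin u\;v_l\in\mathfrak g$.

For $l=d+1$, the map $c(t)$ moves $z$ along $v_{d+1}$ and changes $u$ to $G^{-1}(G(u+t)-t)$. Hence, $c'(0)=(1-1/G'(u))\,v_{d+1}$. To compute $G'$, let $\omega(t)=\cosh t+\sinh t\,\sin u(0)$. Along $\dot u=\cos u$, we have $\sin u(t)=\dot\omega/\omega$, because both sides solve $\dot f=1-f^2$ with the same initial value. The variational equation then gives $1/G'=\omega(1)$, and so
$$(1-\cosh1-\sinh1\,\sin u)\,v_{d+1}\in\mathfrak g .$$
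Subtracting the same field with $\varphi$ replaced by $\varphi+\pi$, we find $\sin u\;v_{d+1}\in\mathfrak g$.

Now let $\Lambda$ be the set of all $k\in L$ such that $e^{\mathrm ik\cdot z}v\in\mathfrak g\otimes\mathbb C$ for every $v\in\mathbb C^{d+1}$. As $\varphi$ is arbitrary and the $v_l$ form a basis, $\Lambda$ contains all $\pm k_s$.

*All periodic fields belong to $\mathfrak g$.* We have
$$[e^{\mathrm ik\cdot z}v,\ e^{\mathrm ik'\cdot z}v']=\mathrm i\,e^{\mathrm i(k+k')\cdot z}\big((k'\cdot v)v'-(k\cdot v')v\big).$$
Suppose that $k,k'\in\Lambda$ are linearly independent. Taking $k\cdot v'=1$ and $k'\cdot v=0$, we obtain every amplitude in the hyperplane annihilated by $k'$. By symmetry, we also obtain the hyperplane annihilated by $k$. These two hyperplanes span $\mathbb C^{d+1}$, so $k+k'\in\Lambda$.

Starting from $\pm k_s$ and adding vectors $\pm k_{s'}$ one at a time, with $s'\neq s$ first, we reach every element of $L$ that has at least two non-zero coordinates. Since $d+1\ge2$, the identity $mk_s=(mk_s+k_{s'})-k_{s'}$ gives the remaining non-zero elements. Finally, for $k'=-k$ and $k\cdot v=1$, the bracket is the constant field $-\mathrm i(v'+(k\cdot v')v)$, which depends invertibly on $v'$. Thus $0\in\Lambda$, and $\Lambda=L$.

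By Fourier approximation, $\mathfrak g$ contains every smooth periodic vector field. The time-one map of a smooth time-dependent periodic field $V_t$ is the limit of the products $\exp(\frac1mV_{(m-1)/m})\circ\dots\circ\exp(\frac1mV_0)$. Hence, it lies in $\overline\Gamma$.

*Extraction of a square root.* By the disc theorem and the isotopy extension theorem [10, Chapter 8], $g$ extends to the time-one map $\tilde g$ of a compactly supported time-dependent vector field on $\mathbb R^{d+1}$. Let $B$ be a closed ball whose interior contains $\mathbb B$ and that support.

Let $\rho$ be the rotation by $\pi$ about an affine subspace of codimension two that is disjoint from $B$. Then $\rho^2=\mathrm{id}$ and $\rho(B)\cap B=\emptyset$. Cutting off the generator of the rotation far away, we obtain a time-one map $\tilde\rho$ of a compactly supported field that agrees with $\rho$ on $B\cup\rho(B)$. Put $f=\tilde\rho\circ\tilde g$. For $z\in\mathbb B$, the point $f(z)=\rho(g(z))$ lies outside $B$ and is fixed by $\tilde g$. Therefore $f^2(z)=g(z)$.

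For $\lambda>0$ small, the map $z\mapsto\lambda f(z/\lambda)$ is generated by a time-dependent field supported in the interior of a period cell that contains $\lambda B$. Its periodic extension $f_\lambda$ belongs to $\overline\Gamma$, and $\lambda^{-1}f_\lambda^2(\lambda z)=g(z)$ on $\mathbb B$. Approximating $f_\lambda$ by $F\in\Gamma$ completes the proof. $\square$

### 5.4 Proof of Theorem 3.4

Let $n\ge3$, and let $g$, $r$, and $\beta$ be given. Choose a closed ball $B$ containing $\mathbb B\cup g(\mathbb B)$ in its interior. By Theorem 3.3, there are $\lambda$ and $F$ such that $\lambda^{-1}F^2(\lambda\,\cdot)$ is $\beta/2$-close to $g$ in $C^r(\mathbb B)$ and maps $\mathbb B$ into $\operatorname{int}B$.

We apply Theorem 3.2 to the balls $\lambda\mathbb B\subset\lambda B$, with an accuracy that is sufficiently small in terms of $\beta$, $\lambda$, and $r$. Then $\sigma(z)=\sigma_{\theta_0,J}(\lambda z)$ has the properties required in Definition 3.2. By Theorem 3.1, the orbits involved satisfy $|I-J|\le1$ and $|y|\le CJ^{-2}$. As $J$ is arbitrarily large, they are arbitrarily close to $\mathcal C$.

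Now suppose that a planar polynomial vector field is universal. Take an increasing embedding $g$ of $[-1,1]$ with $m$ hyperbolic fixed points in the interior. Every $C^1$-close first return map also has at least $m$ hyperbolic fixed points, and these lie on distinct limit cycles. Since $m$ is arbitrary, the field has infinitely many limit cycles, which contradicts [7, 12]. $\square$

## 6 Examples: invariant sets of various types

Theorem 3.4 transfers to $X$ every property of ball embeddings that persists under $C^r$-small perturbations. We record two instances.

**Corollary 6.1.** *Let $g$ be as in Theorem 3.3, and let $A\subset\operatorname{int}\mathbb B$ be a compact $g$-invariant set. Let $\mathcal V$ be a neighbourhood of $\mathcal C$.*

1. *If $A$ is a locally maximal hyperbolic set, then $X_P$ has infinitely many disjoint hyperbolic sets in $\mathcal V$, each orbitally equivalent to the suspension of $g|_A$.*
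2. *If $A$ is a normally hyperbolic submanifold, then $X_P$ has infinitely many disjoint normally hyperbolic invariant manifolds in $\mathcal V$, each diffeomorphic to the mapping torus of $g|_A$.*

*If $A$ is attracting, then so are these sets.*

*Proof.* Both kinds of invariant sets persist under $C^1$-small perturbations of $g$, together with the property of being attracting. In the first case, the dynamics on the set is preserved up to conjugacy [13]. In the second, the manifold and the restricted map change by a $C^1$-small amount [11]. Theorem 3.4 therefore yields one copy in $\{|I-J|\le1\}$ for arbitrarily large $J$. Copies whose values of $J$ differ by more than $2$ are disjoint. $\square$

For $n=3$, the one field $X$ thus has infinitely many suspended Plykin attractors, and likewise for every other hyperbolic attractor or repeller of an orientation-preserving disc embedding. For general $n\geq3$, we may take for $A$ a pointwise fixed, normally attracting torus of codimension one in $\mathbb R^{n-1}$. Then $X$ has infinitely many normally hyperbolic invariant $(n-1)$-tori. As a by-product, the numbers of such tori introduced in [16] are infinite in all dimensions $n\ge3$, from some degree onwards. Tori of higher codimension are treated in [17].

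## 7 Conclusions

We have shown that, from dimension three onwards, one polynomial vector field can approximate all orientation-preserving ball embeddings by its first return maps. The proof rests on a two-way correspondence, which resembles the one in [18]: a flow with jumps is reduced to explicit associated maps, and prescribed compositions of these maps are realised by the flow. The infinitely many parameters that universality seems to require are supplied by the phases (3.3), sampled along longer and longer periodic orbits of the PAM (3.1).

Our result has clear limits. The degree of $X$ is large, and we have not tried to reduce it; we do not know whether quadratic vector fields in $\mathbb R^3$ can be universal. The windows are extremely small, and our proof gives no bound on $J$ in terms of the target, which is why we present no simulations. We control return maps, but not the way in which the corresponding tubes are knotted in $\mathbb R^n$. Finally, the fields $X_P$ are highly degenerate along $\mathcal C$, so nothing is asserted about typical coefficients. It would be interesting to know whether the jump mechanism can be adapted to divergence-free or Hamiltonian polynomial vector fields.
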